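\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\newcommand{\fl}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\cl}[1]{\left\lceil #1 \right\rceil}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The $k$-chromatic Ramsey number of bounded-degree graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given integers $t>k\ge1$ and a graph $H$, write $R^t_k(H)$ for the smallest $N$ for which every
$t$-colouring of the edges of $K_N$ has a copy of $H$ with at most $k$ colours. For graphs of bounded
degree we bound this number by its value for a single clique: if $H$ has $n$ vertices and maximum
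degree $\Delta$, then $R^t_k(H)\le 5\binom tk^{1/(2\Delta)}R^t_k(K_{4\Delta})^2\,n/\Delta$. In
particular the classical Ramsey number of $H$ is at most $2^{16\Delta}n$, which matches the lower
bound of Graham, R\"odl and Ruci\'nski up to the constant in the exponent. For $t$ colours we obtain
$t^{8t\Delta}n$, and $t^{O(t\sqrt m)}$ for graphs with $m$ edges and no isolated vertices; both
exponents have the optimal order. For $k=t-1$ we show that the worst ratio $R^t_{t-1}(H)/n$ changes
its behaviour at $t=\Theta(\Delta)$ and again at $t=\Theta(\Delta^2)$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

By Ramsey's theorem~\cite{Ram30}, a given graph $H$ appears monochromatically in every $t$-colouring
of the edges of a large enough complete graph. The least order that suffices is the \emph{$t$-colour
Ramsey number} of $H$. It is exponential for cliques, but Chv\'atal, R\"odl, Szemer\'edi and
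Trotter~\cite{CRST83}, confirming a conjecture of Burr and Erd\H{o}s~\cite{BE75}, proved that for two
colours it is at most $c(\Delta)n$ whenever $H$ has $n$ vertices and maximum degree $\Delta$. Their
constant is of tower type. Eaton~\cite{Eat98} reduced it to a double exponential, and Graham, R\"odl
and Ruci\'nski~\cite{GRR00} proved $2^{\Omega(\Delta)}\le c(\Delta)\le2^{O(\Delta\log^2\Delta)}$. The
best upper bound known to us is $2^{O(\Delta\log\Delta)}$, due to Conlon, Fox and
Sudakov~\cite{CFS12}. The bound $2^{O(\Delta)}$ was obtained for bipartite graphs by
Conlon~\cite{Con09} and by Fox and Sudakov~\cite{FS09}, and whether it holds in general is a
well-known problem. For three or more colours the gap is wider, the best bound known to us being
$2^{O_t(\Delta^2)}$~\cite{FS09}. Graphs of given size present a similar picture.
Sudakov~\cite{Sud11} proved the conjecture of Erd\H{o}s that a graph with $m$ edges and no isolated
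vertices has two-colour Ramsey number $2^{O(\sqrt m)}$, and asked about more colours; Johst and
Person~\cite{JP16} gave the bound $t^{O(tm^{2/3})}$. The survey~\cite{CFS15} discusses these problems.

Erd\H{o}s, Hajnal and Rado~\cite{EHR65} proposed to allow the copy of $H$ several colours. For
$t>k\ge1$, the \emph{$k$-chromatic Ramsey number} $R^t_k(H)$ is the smallest $N$ for which every
$t$-colouring of $K_N$ has a copy of $H$ with at most $k$ colours. Thus $R^t_1(H)$ is the classical
number. At the other end, $k=t-1$, cliques were treated by Erd\H{o}s and Szemer\'edi~\cite{ES72}, and
the study of sparse graphs, begun by Chung and Liu~\cite{CL78}, has gone one family at a time.
Buci\'c and Khamseh~\cite{BK23} showed that paths satisfy
\begin{equation}\label{eq:BK}
  R^t_{t-1}(P_n)=n+\fl{\frac{n-2}{2^t-2}},
\end{equation}
and Khamseh and Safareh~\cite{KS26} determined $R^3_2(C_n)$ for all $n$.

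Both lines of work concern the quantity
\[
  c^t_k(\Delta):=\sup\bigl\{R^t_k(H)/|H| : H\text{ has maximum degree at most }\Delta\bigr\}.
\]
Trivially $c^t_k(\Delta)\ge R^t_k(K_{\Delta+1})/(\Delta+1)$. We show that a slightly larger clique
gives an upper bound, for all $t$ and $k$.

\begin{theorem}\label{thm:main}
Let $t>k\ge1$ and $\Delta\ge1$. Every graph $H$ with $n$ vertices and maximum degree at most $\Delta$
satisfies
\[
  R^t_k(H)\le\frac5\Delta\binom tk^{1/(2\Delta)}R^t_k(K_{4\Delta})^2\,n .
\]
\end{theorem}

This is proved in Subsection~\ref{sub:end}. For $k=1$ it settles the problem of Graham, R\"odl and
Ruci\'nski for any number of colours, and the same method answers Sudakov's question.

\begin{theorem}\label{thm:classical}
Let $t\ge2$.
\begin{enumerate}
\item[(i)] If $H$ has $n$ vertices and maximum degree at most $\Delta\ge1$, then
  $R^t_1(H)\le t^{8t\Delta}n$. Moreover $\log c^t_1(\Delta)=\Theta(t\Delta\log t)$, uniformly in
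  $t,\Delta\ge2$.
\item[(ii)] If $H$ has $m\ge1$ edges and no isolated vertices, then
  $R^t_1(H)\le t^{21t\cl{\sqrt m\,}}$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorems~\ref{thm:main} and~\ref{thm:es}, $c^t_1(\Delta)\le5t^{1/2}t^{8t\Delta-2t}\le
t^{8t\Delta}$. For $\Delta\ge2$, Theorem~\ref{thm:ym} gives $c^t_1(\Delta)\ge
t^{t\Delta/80}/(\Delta+1)$, and also $c^t_1(\Delta)\ge R^2_1(K_3)/3=2$. This proves (i). Part (ii) is
Proposition~\ref{prop:edges}.
\end{proof}

Cliques show, by Theorem~\ref{thm:ym}, that the exponent in (ii) also has the right order. For
$k=t-1$ we find three regimes. In the last of them the excess over $n$ decays exponentially in $t$,
as it does in~\eqref{eq:BK}.

\begin{theorem}\label{thm:avoid}
There is an absolute constant $C\ge1$ such that, for all $\Delta\ge1$, the bounds in
Table~\ref{tab:avoid} hold.
\end{theorem}

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
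\begin{tabular}{@{}lccc@{}}
\toprule
range & $2\le t\le4\Delta$ & $4\Delta\le t\le\binom{\Delta+1}2$ & $t\ge C\Delta^2$\\
\midrule
lower bound & $\frac16e^{\Delta/(2t)}$ & $1+\Delta/(4t)$ & $1+e^{-2t/\Delta}$\\
upper bound & $t^{C\Delta/t}$ & $1+4\Delta/t$ & $1+e^{-t/(C\Delta)}$\\
\bottomrule
\end{tabular}
\caption{Bounds on $c^t_{t-1}(\Delta)$.}
\label{tab:avoid}
\end{table}

\begin{proof}
The lower bounds are Propositions~\ref{prop:lowA}, \ref{prop:lowB} and~\ref{prop:lowC}. The first
upper bound follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:esz} with $s=4\Delta$. The other
two are Proposition~\ref{prop:middle} and Theorem~\ref{thm:many}.
\end{proof}

Section~\ref{sec:lower} contains the lower bounds. Section~\ref{sec:embed} proves that a graph with
many copies of $K_{4\Delta}$ contains all graphs of maximum degree $\Delta$ up to a linear size,
deduces Theorem~\ref{thm:main}, and extends it to hypergraphs. Section~\ref{sec:many} treats $k=t-1$
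with $t\ge4\Delta$. We do not close the factor $\log t$ in the exponent in the first column of
Table~\ref{tab:avoid}, which comes from the Erd\H{o}s--Szemer\'edi bound for cliques. Our method also
does not cover degenerate graphs of unbounded degree, whose Ramsey numbers are linear by a theorem of
Lee~\cite{Lee17}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
All graphs are finite and simple. We write $|G|$ and $e(G)$ for the numbers of vertices and edges of
$G$, $N_G(v)$ and $\deg_G(v)$ for the neighbourhood and the degree of a vertex, and $N_G(S)$ for the
union of the neighbourhoods of the vertices in $S$. We put $[s]:=\{1,\dots,s\}$. An \emph{ordered
$s$-clique} is a sequence of $s$ distinct, pairwise adjacent vertices. Constants hidden by $O$,
$\Omega$ and $\Theta$ are absolute unless a subscript says otherwise.

\emph{Colourings.} Colourings are colourings of edges, with colour set $[t]$. The spanning subgraph
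formed by the edges of colour $i$ is denoted by $F_i$. A subgraph \emph{avoids} $i$ if it has no edge
of $F_i$, and is \emph{colour-avoiding} if it avoids some colour.

\subsection{Cited results}

\begin{theorem}[Erd\H{o}s--Szekeres~\cite{ES35}]\label{thm:es}
Every graph on at least $\binom{a+b-2}{a-1}$ vertices has a clique of order $a$ or an independent set
of order $b$. For $t,s\ge2$ we have $R^t_1(K_s)\le t^{t(s-1)}$.
\end{theorem}

\begin{theorem}[Yang--Mao~{\cite[Theorem~1.1]{YM26}}]\label{thm:ym}
For $t\ge2$ and $s\ge3$ we have $R^t_1(K_s)>t^{ts/80}$.
\end{theorem}

Theorem~\ref{thm:ym} is used only to show that the bounds in Theorem~\ref{thm:classical} are sharp.

\begin{theorem}[Sauer--Spencer~\cite{SS78}]\label{thm:ss}
If $H$ and $F$ are graphs on $n$ vertices with maximum degrees $\Delta_1$ and $\Delta_2$, and
$2\Delta_1\Delta_2<n$, then the complement of $F$ contains a copy of $H$.
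\end{theorem}

\begin{theorem}[McDiarmid~\cite{McD72}]\label{thm:equit}
If the edges of a graph can be partitioned into $t$ matchings, possibly empty, then they can be
partitioned into $t$ matchings whose sizes differ by at most one.
\end{theorem}

\section{Lower bounds and complete graphs}\label{sec:lower}

\subsection{Lower bounds}

\begin{proposition}\label{prop:lowA}
If $2\le t\le4\Delta$, then $R^t_{t-1}(K_{\Delta+1})>\frac16e^{\Delta/(2t)}(\Delta+1)$.
\end{proposition}

\begin{proof}
Let $s:=\Delta+1$ and $N:=\fl{se^{\Delta/(2t)}/6}$. In a uniformly random $t$-colouring of $K_N$, the
expected number of colour-avoiding copies of $K_s$ is at most
$t(eN/s)^se^{-s\Delta/(2t)}\le t(e/6)^s<1$, as $t\le4\Delta\le2^s$.
\end{proof}

\begin{proposition}\label{prop:lowB}
If $\Delta+1\le t\le\binom{\Delta+1}2$, then
$R^t_{t-1}(K_{\Delta+1})\ge\bigl(1+\frac\Delta{4t}\bigr)(\Delta+1)$.
\end{proposition}

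\begin{proof}
Let $x:=\fl{\binom{\Delta+1}2/t}$, so that $x\ge1$ and $x\ge\Delta(\Delta+1)/(4t)$. The edges of
$K_{\Delta+1}$ split into $\Delta+1$ matchings, and hence, by Theorem~\ref{thm:equit}, into $t$
matchings with at least $x$ edges each. Use these as colour classes and extend the colouring
arbitrarily to $K_{\Delta+x}$. A set of $\Delta+1$ vertices omits only $x-1$ vertices, so it contains
an edge of every matching. Hence $R^t_{t-1}(K_{\Delta+1})\ge\Delta+1+x$.
\end{proof}

The next colouring is the layered one used for paths and cycles in~\cite{BK23,KS26}.

\begin{proposition}\label{prop:lowC}
If $H$ is a disjoint union of copies of $K_{\Delta+1}$ and $|H|=n$, then $R^t_{t-1}(H)\ge
n+\fl{ne^{-t/\Delta}/\Delta}$. Consequently $c^t_{t-1}(\Delta)\ge1+e^{-2t/\Delta}$ for $t\ge\Delta^2$.
\end{proposition}

\begin{proof}
We may assume that $y:=\fl{ne^{-t/\Delta}/\Delta}\ge1$. Put $s_0:=0$ and
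$s_i:=s_{i-1}+\fl{s_{i-1}/\Delta}+y$. Then $s_i+\Delta y\le(1+1/\Delta)(s_{i-1}+\Delta y)$, so
$s_t\le\Delta ye^{t/\Delta}\le n$. Partition the vertices of $K_{n+y-1}$ into $A_1,\dots,A_t$ with
$|A_i|=s_i-s_{i-1}$ for $i<t$; then $|A_t|\ge s_t-s_{t-1}$. Give colour $\min\{i,j\}$ to every edge
with ends in $A_i$ and $A_j$.

Suppose that a copy of $H$ avoids $i$. Each of its components that meets $A_i$ has one vertex in
$A_i$ and $\Delta$ vertices in $A_1\cup\dots\cup A_{i-1}$. So the copy uses at most
$\fl{s_{i-1}/\Delta}$ vertices of $A_i$ and misses at least $y$ vertices, which is impossible. For
the last assertion let $n\to\infty$ and use $\Delta\le e^{t/\Delta}$.
\end{proof}

\subsection{Complete graphs}

The first lemma is the averaging argument of Erd\H{o}s~\cite{Erd62}.

\begin{lemma}\label{lem:count}
Let $N\ge R:=R^t_k(K_s)$ and $\gamma:=\frac s{eR}\binom tk^{-1/s}$. In every $t$-colouring of $K_N$
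there are $k$ colours whose union contains at least $\gamma^sN^s$ ordered $s$-cliques.
\end{lemma}

\begin{proof}
Every set of $R$ vertices contains a copy of $K_s$ with at most $k$ colours. By double counting there
are at least $\binom Ns/\binom Rs\ge(N/R)^s$ such copies. Each has $s!\ge(s/e)^s$ orderings, and
there are $\binom tk$ sets of $k$ colours.
\end{proof}

The second is due to Erd\H{o}s and Szemer\'edi~\cite{ES72}. We recall their proof, since we need the
bound for all $s\ge t$.

\begin{lemma}\label{lem:esz}
If $s\ge t\ge2$, then $R^t_{t-1}(K_s)\le t^{O(s/t)}$.
\end{lemma}

\begin{proof}
Let $b:=\fl{8s/t}\le4s$ and $B:=t^{8s/t}e^{5s/t}$. Then
$\sum_{j\le b}\binom{s+b}j\le t^b(1+1/t)^{s+b}\le B$. Put $N:=\cl{4(s+B^2)}=t^{O(s/t)}$, take a
$t$-colouring of $K_N$, and let $F$ be a colour class with the fewest edges. The set $V'$ of vertices
with degree at most $2N/t$ in $F$ has at least $N/2$ elements. Let $I$ be a largest subset of $V'$
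that is independent in $F$; we may assume that $|I|<s$.

At most $N/4$ vertices have more than $b$ neighbours in $I$. So at least $B^2$ vertices of
$V'\setminus I$ have at most $b$, and at least $B$ of these have the same neighbourhood $J$ in $I$.
No $b+1$ of them are independent, as they could replace $J$ and enlarge $I$. By Theorem~\ref{thm:es}
they contain a copy of $K_s$ in $F$, and this copy is colour-avoiding.
\end{proof}

\section{Graphs with many cliques}\label{sec:embed}

\begin{theorem}\label{thm:embed}
Let $\Delta\ge1$ and $\gamma>0$, and let $G$ be a graph on $N$ vertices with at least
$(\gamma N)^{4\Delta}$ ordered $4\Delta$-cliques. Then $G$ contains every graph $H$ with maximum
degree at most $\Delta$ and at most $\gamma^2N/(10\Delta)$ vertices.
\end{theorem}

The idea is to fix a random clique $z_1,\dots,z_{4\Delta}$ and to embed $H$ in $4\Delta$ rounds. In
round $j$ we use only common neighbours of $z_{j+1},\dots,z_{4\Delta}$. Then $z_j$ is adjacent to
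everything used before round $j$, so it lies in the set of candidates of every vertex that is still
waiting. A random clique is unlikely to hit many small sets, so each vertex has many candidates in
some rounds, and we let it wait for such a round.

Bounding the number of tuples with few common neighbours by means of random vertices is dependent
random choice; see~\cite{FS11}. Nested neighbourhoods appear in~\cite{FS09,Lee17}, and our weight
function is a form of the device of~\cite{Con09,FS09} for keeping partially embedded neighbourhoods
extendable. In those papers the part of the host graph that receives a vertex is fixed in advance by a
proper colouring of $H$, and each part needs about $\Delta$ random vertices. The new point is that the
round is not prescribed, so that a single random vertex per round is enough.

\emph{Conventions.} Until Subsection~\ref{sub:end}, $V$ is the vertex set of $G$, $n:=|H|$ and
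\[
  s:=4\Delta,\qquad \eps:=\frac{\gamma^2}{5\Delta},\qquad \theta:=\frac{\eps N}{2\Delta}.
\]
The hypotheses give $\gamma\le1$ and $n\le\eps N/2$.

\subsection{Records}

\begin{definition}\label{def:record}
A \emph{mark} is a pair $(x,\tau)\in V\times[s]$. A \emph{record} is a sequence
$Q=((x_1,\tau_1),\dots,(x_h,\tau_h))$ of marks with $0\le h\le\Delta$. Let $T=(z_1,\dots,z_s)$ be an
ordered $s$-clique of $G$. For $j\in[s]$, let $L_j(T,Q)$ be the set of common neighbours in $G$ of
\[
  \{z_{j+1},\dots,z_s\}\cup\{x_i:\tau_i<j\};
\]
if this set is empty, then $L_j(T,Q)=V$. The record $Q$ is \emph{compatible} with $T$ if
$x_iz_j\in E(G)$ whenever $\tau_i<j$. It is \emph{bad} for $T$ if it is compatible with $T$ and
$|L_j(T,Q)|<\eps N$ for at least $3\Delta$ values of $j$.
\end{definition}

\begin{lemma}\label{lem:bad}
Each record is bad for at most $\eps^{3\Delta}N^s$ ordered $s$-cliques.
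\end{lemma}

\begin{proof}
Fix $Q$. The set $L_j=L_j(T,Q)$ depends on $T$ only through $z_{j+1},\dots,z_s$. We can therefore
generate a random sequence backwards, choosing $z_j$ uniformly from $L_j$ for $j=s,s-1,\dots,1$ and
giving up if $L_j$ is empty. If $Q$ is compatible with an ordered clique $T$, then $z_j\in L_j(T,Q)$
for every $j$, so $T$ is generated with probability $\prod_j|L_j(T,Q)|^{-1}$. If $Q$ is bad for $T$,
this probability is at least $\eps^{-3\Delta}N^{-s}$. The probabilities sum to at most $1$.
\end{proof}

\subsection{The choice of the clique}

For a record $Q$ of length $h$ define
\[
  \Phi_T(Q):=\sum_{Q'}\theta^{\,h-h'},
\]
where $Q'$ runs over the records that are bad for $T$ and have $Q$ as an initial segment, including
$Q$ itself if it is bad, and $h'$ is the length of $Q'$. Call $Q$ \emph{safe} for $T$ if
$\Phi_T(Q)<1$. We write $Q+\xi$ for the record obtained by appending the mark $\xi$ to $Q$.

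\begin{lemma}\label{lem:safe}
There is an ordered $s$-clique $T$ for which the following hold.
\begin{enumerate}
\item[(a)] The empty record is safe.
\item[(b)] No safe record is bad.
\item[(c)] If $Q$ is safe and has length less than $\Delta$, then $Q+\xi$ is safe for all but fewer
  than $\theta$ marks $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (b) and (c) hold for every $T$. A bad record contributes $1$ to its own weight, and
$\sum_\xi\Phi_T(Q+\xi)\le\theta\,\Phi_T(Q)$ by the definition.

For (a), choose $T$ uniformly among the ordered $s$-cliques. By Lemma~\ref{lem:bad}, each record is
bad with probability at most $\eps^{3\Delta}\gamma^{-4\Delta}$. There are $(sN)^h$ records of length
$h$, and $sN/\theta=8\Delta^2/\eps\ge2$. Hence
\[
  \mathbb E\,\Phi_T(\emptyset)\le\frac{\eps^{3\Delta}}{\gamma^{4\Delta}}
  \sum_{h=0}^{\Delta}\Bigl(\frac{8\Delta^2}{\eps}\Bigr)^{h}
  \le2\Bigl(\frac{8\Delta^2\eps^2}{\gamma^4}\Bigr)^{\Delta}
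  =2\Bigl(\frac8{25}\Bigr)^{\Delta}<1 .\qedhere
\]
\end{proof}

\subsection{The embedding}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Fix $T=(z_1,\dots,z_s)$ as in Lemma~\ref{lem:safe}. We embed vertices of $H$ one at a time, in rounds
$1,\dots,s$. Every vertex $w$ of $H$ has a record $Q_w$, initially empty. When a neighbour of $w$ is
mapped to $x$ in round $j$, the mark $(x,j)$ is appended to $Q_w$. We keep all these records safe;
initially they are safe by Lemma~\ref{lem:safe}(a).

\emph{Step 1: one round.} In round $j$ we examine, in any order, the vertices that are not yet
embedded. We embed the examined vertex $v$ if and only if
\begin{equation}\label{eq:rule}
  \text{no neighbour of $v$ has been embedded in round $j$, and }\ |L_j(T,Q_v)|\ge\eps N .
\end{equation}
Its image is a vertex $x\in L_j(T,Q_v)$ that has not yet been used as an image and for which
$Q_w+(x,j)$ is safe for every $w\in N_H(v)$. Such a vertex exists. Indeed, each of these records
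$Q_w$ has length less than $\Delta$, because $v$ is not yet embedded. So by Lemma~\ref{lem:safe}(c)
the two requirements exclude fewer than $n+\Delta\theta\le\eps N$ vertices.

\emph{Step 2: edges are preserved.} By~\eqref{eq:rule}, all embedded neighbours of $v$ were embedded
before round $j$. Thus $x\in L_j(T,Q_v)$ is adjacent to all their images, and the map remains an
embedding. Moreover $x$ is adjacent to $z_{j+1},\dots,z_s$, so all records remain compatible with $T$.

\emph{Step 3: every vertex is embedded.} Suppose that $v$ is not embedded after round $s$, and let
$Q$ be its final record. There are at least $s-\Delta=3\Delta$ rounds in which no neighbour of $v$
was embedded. In such a round $j$, the record $Q_v$ consisted of exactly those marks $(x,\tau)$ of $Q$
with $\tau<j$, so $L_j(T,Q_v)=L_j(T,Q)$. Since $v$ was not embedded, \eqref{eq:rule} gives
$|L_j(T,Q)|<\eps N$. By Step~2, $Q$ is compatible with $T$. So $Q$ is both bad and safe,
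contradicting Lemma~\ref{lem:safe}(b).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sub:end}

Let $R:=R^t_k(K_{4\Delta})$, $Y:=\binom tk^{1/(2\Delta)}R^2n/\Delta$ and $N:=\fl{5Y}$. As
$R\ge4\Delta$, we have $Y\ge4R\ge16$, so $N\ge4.7Y\ge R$. Given a $t$-colouring of $K_N$, apply
Lemma~\ref{lem:count} with $s=4\Delta$, and let $G$ be the union of the $k$ colours that it provides.
The value of $\gamma$ in that lemma satisfies
\[
  \frac{10\Delta n}{\gamma^2}=\frac{5e^2}8\,Y<4.7Y\le N .
\]
So $G$ contains $H$ by Theorem~\ref{thm:embed}.\qed

\subsection{Graphs of given size and hypergraphs}

\begin{proposition}\label{prop:edges}
If $H$ has $m\ge1$ edges and no isolated vertices, then $R^t_1(H)\le t^{21t\cl{\sqrt m\,}}$.
\end{proposition}

\begin{proof}
Let $\Delta:=\cl{\sqrt m\,}$, $N:=t^{21t\Delta}$ and $\beta:=t^{-6t\Delta}$. Then $|H|\le2\Delta^2$,
and at most $2\Delta$ vertices of $H$ have degree greater than $\Delta$. Let $H'$ be obtained by
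deleting them.

By Lemma~\ref{lem:count} and Theorem~\ref{thm:es}, every $t$-colouring of $K_N$ has a colour class
$F$ with at least $(\beta N)^{6\Delta}$ ordered $6\Delta$-cliques. At least
$\beta^{6\Delta}N^{4\Delta}$ of them begin with the same ordered $2\Delta$-clique $Z$. Let $G$ be the
subgraph of $F$ induced by the common neighbourhood of $Z$. Theorem~\ref{thm:embed} applies to $G$
with $\gamma=\beta^{3/2}N/|G|$, and
\[
  \frac{\gamma^2|G|}{10\Delta}\ge\frac{\beta^3N}{10\Delta}\ge\frac{64^\Delta}{10\Delta}\ge2\Delta^2 .
\]
So $G$ contains $H'$, and the deleted vertices can be mapped into $Z$.
\end{proof}

For an $r$-uniform hypergraph $H$, define $R^t_k(H)$ by colouring the edges of the complete
$r$-uniform hypergraph $K^{(r)}_N$.

\begin{theorem}\label{thm:hyper}
Let $r\ge2$, $\Delta\ge1$ and $D:=(r-1)\Delta$. If $H$ is an $r$-uniform hypergraph with $n$ vertices,
each in at most $\Delta$ edges, then
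\[
  R^t_k(H)\le\frac{5\cdot2^{\Delta/2}}D\binom tk^{1/(2D)}R^t_k\bigl(K^{(r)}_{4D}\bigr)^2\,n .
\]
\end{theorem}

\begin{proof}
Call two vertices of $H$ neighbours if they share an edge, so that each vertex has at most $D$
neighbours. A clique of the host hypergraph $G$ is a set all of whose $r$-subsets are edges. We
repeat the proof of Theorem~\ref{thm:embed} with $s:=4D$, $\eps:=\gamma^2/(5\cdot2^{\Delta/2}D)$,
$\theta:=\eps N/(2D)$ and $n\le\eps N/2$.

Number the edges at each vertex of $H$ by distinct elements of $[\Delta]$. A mark is now a triple
$(x,\tau,I)$ with $I\subseteq[\Delta]$, and a record has at most $D$ marks. When $v$ is mapped to $x$
in round $j$, each neighbour $w$ receives the mark $(x,j,I)$, where $I$ lists the edges at $w$ that
contain $v$. For a record $Q$ and $a\in[\Delta]$, let $X_{a,j}$ be the set of all $x$ for which $Q$
has a mark $(x,\tau,I)$ with $\tau<j$ and $a\in I$. Let $L_j(T,Q)$ consist of the vertices $y$ such
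that $X_{a,j}\cup\{y,z_{j+1},\dots,z_s\}$ is a clique for every $a$. Call $Q$ compatible with $T$ if
$z_j\in L_j(T,Q)$ for every $j$, and bad if in addition at least $3D$ of these sets have fewer than
$\eps N$ elements.

The proof of Lemma~\ref{lem:bad} gives the bound $\eps^{3D}N^s$. There are $2^\Delta sN$ marks, so
the expectation in Lemma~\ref{lem:safe} is at most $2(2^\Delta\cdot8D^2\eps^2/\gamma^4)^D<1$.
By~\eqref{eq:rule}, each round embeds at most one vertex of any edge of $H$. By induction, at the
start of round $j$ the image of the embedded part of each edge forms a clique together with
$z_j,\dots,z_s$. So records stay compatible and fully embedded edges are mapped to edges. Steps~1
and~3, Lemma~\ref{lem:count} and the computation in Subsection~\ref{sub:end} carry over with $D$ in
place of $\Delta$, the last with the extra factor $2^{\Delta/2}$.
\end{proof}

For $r=3$, the Erd\H{o}s--Rado bound $R^t_1(K^{(3)}_s)\le2^{2^{O_t(s)}}$~\cite{ER52} now gives
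$R^t_1(H)\le2^{2^{O_t(\Delta)}}n$. This removes a factor $\log\Delta$ from the top exponent in the
bound of Conlon, Fox and Sudakov~\cite{CFS09}.

\section{At least $4\Delta$ colours}\label{sec:many}

Throughout this section $H$ is a graph with $n$ vertices and maximum degree at most $\Delta$, where
$\Delta\ge1$.

\begin{proposition}\label{prop:middle}
If $t\ge4\Delta$, then $R^t_{t-1}(H)\le n+\fl{4\Delta n/t}$.
\end{proposition}

\begin{proof}
Let $N:=n+\fl{4\Delta n/t}\le2n$. In a $t$-colouring of $K_N$, some colour class $F$ has fewer than
$2n^2/t$ edges. Repeatedly delete from $F$ a vertex whose current degree is at least $n/(2\Delta)$.
Fewer than $4\Delta n/t$ vertices are deleted, and Theorem~\ref{thm:ss} applies to any $n$ of the
others.
\end{proof}

\begin{theorem}\label{thm:many}
There is an absolute constant $C$ such that $R^t_{t-1}(H)\le n+\fl{e^{-t/(C\Delta)}n}$ whenever
$t\ge C\Delta^2$.
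\end{theorem}

The obstacle to avoiding a colour is the set of vertices at which most edges have that colour. We
find a colour for which nearly all these vertices have enough room for their neighbourhoods. As in
the packing theorem of Alon and Yuster~\cite{AY13}, we then cover the vertices of large degree first.
We finish with the switching argument of Sauer and Spencer~\cite{SS78}.

\emph{Conventions.} We fix an integer $x\ge0$, put $N:=n+x$ and $\lambda:=\ln\frac N{x+1}$, and fix a
$t$-colouring of $K_N$ with vertex set $V$. The sets $A_i:=\{v:\deg_{F_i}(v)>N/2\}$, for $i\in[t]$,
are pairwise disjoint.

\subsection{The choice of the colour}

We \emph{discard} colours in three ways.

\emph{Peeling.} Start with $U:=\bigcup_iA_i$, and repeat the following while $|U|>x$.
\begin{itemize}
\item[(P1)] If $|A_i\cap U|>|U|/(100\Delta)$ for some $i$, discard $i$ and delete $A_i\cap U$ from $U$.
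\item[(P2)] Otherwise choose $i$ and $v\in A_i\cap U$ such that the set $L_v$ of vertices of $U$
  joined to $v$ in colours other than $i$ has at least $|U|/3$ elements. Put $m_v:=|U|$ and delete
  $v$ from $U$.
\end{itemize}
The choice in (P2) is possible: at least $|U|^2/3$ edges inside $U$ join two different sets $A_i$ and
$A_j$, and the colour of such an edge differs from $i$ or from $j$. Let $X$ be the final set $U$, so
that $|X|\le x$. If $i$ has not been discarded, then every $v\in A_i\setminus X$ was deleted in a
step (P2). As (P1) did not apply at that step,
\begin{equation}\label{eq:few}
  \bigl|\{v'\in A_i\setminus X:m_{v'}\le m_v\}\bigr|\le\frac{m_v}{100\Delta}.
\end{equation}

\emph{Scales.} Let $a^*:=\fl{\log_2\frac N{x+1}}$ and $a_0:=\cl{2\log_2\Delta}$. A vertex $v$ deleted
in a step (P2) has \emph{scale} $a$ if $2^{-a-1}N<m_v\le2^{-a}N$; then $0\le a\le a^*$. Let $U_0:=V$,
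and for $1\le a\le a^*$ let $U_a$ be the first value of $U$ with at most $2^{-a}N$ elements. Put
$\mu_a(S):=2^a|S\cap U_a|/N$ for $S\subseteq V$. Then $\mu_a(V)\le1$, and
\begin{equation}\label{eq:list}
  \mu_a(L_v)>1/6\qquad\text{if $v$ has scale $a$.}
\end{equation}
Let $\rho_a:=\sum_{b=0}^{\min\{a_0,a^*\}}\mu_b$ if $a\le a_0$, and $\rho_a:=\mu_0+\mu_a$ if $a>a_0$.
Call a vertex $y$ \emph{$(i,a)$-heavy} if $\rho_a(N_{F_i}(y))>1/(100\Delta)$. Discard $i$ if, for
some $a\le a^*$, the $(i,a)$-heavy vertices have $\mu_a$-measure greater than $1/100$.

\emph{Size.} Finally, discard $i$ if $e(F_i)>N^2/(10^6\Delta^2)$.

\begin{lemma}\label{lem:discard}
The number of discarded colours is $O(\Delta^2+\Delta\lambda)$.
\end{lemma}

\begin{proof}
Each step (P1) multiplies $|U|$ by less than $1-1/(100\Delta)$, so there are at most
$1+100\Delta\lambda$ such steps. For fixed $y$ and $a$, the vertex $y$ is $(i,a)$-heavy for at most
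$100\Delta\rho_a(V)$ colours $i$. Summing over $y$ with weights $\mu_a$, we see that the scale $a$
discards at most $10^4\Delta\rho_a(V)$ colours. Here
$\sum_a\rho_a(V)\le(a_0+1)^2+2a^*=O(\Delta+\lambda)$. At most $10^6\Delta^2$ colours are discarded
because of their size.
\end{proof}

\subsection{The packing}

\begin{lemma}\label{lem:pack}
If the colour $i$ is not discarded, then some copy of $H$ avoids $i$.
\end{lemma}

\begin{proof}
Put $F:=F_i$, $W:=V\setminus(A_i\cap X)$, $M_0:=\{v:\deg_F(v)>N/(100\Delta)\}$, $M:=M_0\cap W$ and
$A:=A_i\setminus X\subseteq M$. Let $A'$ consist of the vertices of $A$ with scale greater than
$a_0$. The bound on $e(F)$ and~\eqref{eq:few} give
\[
  |M_0|\le\frac{2N}{10^4\Delta},\qquad |A_i|\le\frac{4N}{10^6\Delta^2},\qquad
  |A'|\le\frac N{100\Delta^3}.
\]
In particular $|W|\ge\max\{n,0.99N\}$. Adding isolated vertices to $H$, we may assume that $|H|=|W|$.
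We construct a bijection $f\colon V(H)\to W$ that maps no edge of $H$ into $F$.

\emph{Step 1: the preimage of $M$.} We claim that there is an injection $g\colon M\to V(H)$ with the
following properties.
\begin{itemize}
\item[(a)] The set $g(M)$ is independent in $H$.
\item[(b)] If $v\in A$, then $g(v)$ is at distance at least $3$ from every other vertex of $g(M)$,
  and at distance at least $4$ if $v\in A'$.
\item[(c)] Every $w\in V(H)$ has load at most $3N/4$, where the \emph{load} of $w$ is the sum of
  $\deg_F(v)$ over all $v\in M\setminus A$ with $g(v)\in N_H(w)$.
\end{itemize}
Choose the images greedily, first on $A'$, then on $A\setminus A'$ and then on $M\setminus A$. Avoid
the vertices that are already used or are excluded by (a) or (b), and the neighbours of vertices whose
current load exceeds $N/4$. This ensures (c), since the vertices of $M\setminus A$ have degree at
most $N/2$ in $F$. The total load never exceeds $2\Delta e(F)$, so the number of vertices to be
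avoided is at most
\[
  4\Delta^3|A'|+3\Delta^2|A|+2\Delta|M|+\Delta\cdot\frac{2\Delta e(F)}{N/4}<0.05N<|H| .
\]
This proves the claim. Put $f(g(v)):=v$ for $v\in M$.

\emph{Step 2: the neighbours of $g(A)$.} Go through the vertices $v\in A$ in increasing order of
$m_v$, and let $a$ be the scale of $v$. For each $w\in N_H(g(v))$ in turn, choose $f(w)\in L_v$ so
that it is not $(i,a)$-heavy, was not chosen earlier in this step, and is not adjacent in $F$ to
$f(w')$ for any embedded neighbour $w'\ne g(v)$ of $w$.

We check that this is possible. The first condition excludes a set of $\mu_a$-measure at most $1/100$.
By~\eqref{eq:few}, the second excludes at most $m_v/100$ vertices, which again have $\mu_a$-measure
at most $1/100$. For the third, (b) shows that $w'$ is a neighbour of $g(v')$ for some $v'\in A$, and
that $v'=v$ or $v,v'\notin A'$. In either case the scale $a'$ of $v'$ satisfies
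$\rho_{a'}=\rho_a\ge\mu_a$. Since $f(w')$ is not $(i,a')$-heavy, we have
$\mu_a(N_F(f(w')))\le1/(100\Delta)$. So the total excluded measure is at most $3/100$,
and~\eqref{eq:list} provides $f(w)$. As $\rho_a\ge\mu_0$, the chosen vertex lies outside $M_0$.

\emph{Step 3: the neighbours of $g(M\setminus A)$.} By (b), these vertices have no neighbour in
$g(A)$. Map each of them in turn to an unused vertex outside $M_0$ that is not adjacent in $F$ to the
image of any embedded neighbour. By (c), at most $|M_0|+\Delta|M|+3N/4+N/100<N$ vertices are
excluded.

\emph{Step 4: switching.} Now $f$ is an injection from $S:=g(M)\cup N_H(g(M))$ to $W$ that maps no
edge into $F$, and $|S|\le2\Delta|M|\le N/100$. Extend it to a bijection $V(H)\to W$ that maps as few
edges as possible into $F$. Every vertex outside $S$, and every neighbour of such a vertex, has its
image outside $M_0$.

Suppose that an edge $uw$ is mapped into $F$, where $u\notin S$. Choose $u'\notin S$ so that $f(u')$
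has no $F$-neighbour in $f(N_H(u)\cup\{u\})$ and $f(u)$ has no $F$-neighbour in $f(N_H(u'))$. This is
possible, as at most $|S|+(2\Delta+1)N/(100\Delta)\le0.04N$ vertices are excluded. We have $u'\ne u$
because $f(u)f(w)\in E(F)$. After the images of $u$ and $u'$ are exchanged, no edge at $u$ or $u'$ is
mapped into $F$, and the other edges are unaffected. This contradicts the choice of $f$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:many}}

By Lemmas~\ref{lem:discard} and~\ref{lem:pack}, there is an absolute constant $C_0$ such that
$R^t_{t-1}(H)\le n+x$ whenever $t\ge C_0\Delta(\Delta+\lambda)$. Let $C:=3C_0$,
$\eta:=e^{-t/(C\Delta)}$ and $x:=\fl{\eta n}$. Then $N/(x+1)\le2/\eta$, so $\lambda\le1+t/(C\Delta)$.
If $t\ge C\Delta^2$, this gives $C_0\Delta(\Delta+\lambda)\le2C_0\Delta^2+t/3\le t$, as
required.\qed

\begin{thebibliography}{99}

\bibitem{AY13} N. Alon and R. Yuster, \emph{The Tur\'an number of sparse spanning graphs}, J. Combin.
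Theory Ser. B \textbf{103} (2013), 337--343.

\bibitem{BK23} M. Buci\'c and A. Khamseh, \emph{The $(t-1)$-chromatic Ramsey number for paths},
arXiv:2101.00779.

\bibitem{BE75} S. A. Burr and P. Erd\H{o}s, \emph{On the magnitude of generalized Ramsey numbers for
graphs}, Infinite and Finite Sets, Vol.~I, North-Holland, 1975, 215--240.

\bibitem{CL78} K. M. Chung and C. L. Liu, \emph{A generalization of Ramsey theory for graphs},
Discrete Math. \textbf{21} (1978), 117--127.

\bibitem{CRST83} V. Chv\'atal, V. R\"odl, E. Szemer\'edi and W. T. Trotter, \emph{The Ramsey number of
a graph with bounded maximum degree}, J. Combin. Theory Ser. B \textbf{34} (1983), 239--243.

\bibitem{Con09} D. Conlon, \emph{Hypergraph packing and sparse bipartite Ramsey numbers}, Combin.
Probab. Comput. \textbf{18} (2009), 913--923.

\bibitem{CFS09} D. Conlon, J. Fox and B. Sudakov, \emph{Ramsey numbers of sparse hypergraphs}, Random
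Structures Algorithms \textbf{35} (2009), 1--14.

\bibitem{CFS12} D. Conlon, J. Fox and B. Sudakov, \emph{On two problems in graph Ramsey theory},
Combinatorica \textbf{32} (2012), 513--535.

\bibitem{CFS15} D. Conlon, J. Fox and B. Sudakov, \emph{Recent developments in graph Ramsey theory},
Surveys in Combinatorics 2015, Cambridge Univ. Press, 2015, 49--118.

\bibitem{Eat98} N. Eaton, \emph{Ramsey numbers for sparse graphs}, Discrete Math. \textbf{185} (1998),
63--75.

\bibitem{Erd62} P. Erd\H{o}s, \emph{On the number of complete subgraphs contained in certain graphs},
Magyar Tud. Akad. Mat. Kutat\'o Int. K\"ozl. \textbf{7} (1962), 459--464.

\bibitem{EHR65} P. Erd\H{o}s, A. Hajnal and R. Rado, \emph{Partition relations for cardinal numbers},
Acta Math. Acad. Sci. Hungar. \textbf{16} (1965), 93--196.

\bibitem{ER52} P. Erd\H{o}s and R. Rado, \emph{Combinatorial theorems on classifications of subsets of
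a given set}, Proc. London Math. Soc. (3) \textbf{2} (1952), 417--439.

\bibitem{ES35} P. Erd\H{o}s and G. Szekeres, \emph{A combinatorial problem in geometry}, Compositio
Math. \textbf{2} (1935), 463--470.

\bibitem{ES72} P. Erd\H{o}s and E. Szemer\'edi, \emph{On a Ramsey type theorem}, Period. Math. Hungar.
\textbf{2} (1972), 295--299.

\bibitem{FS09} J. Fox and B. Sudakov, \emph{Density theorems for bipartite graphs and related
Ramsey-type results}, Combinatorica \textbf{29} (2009), 153--196.

\bibitem{FS11} J. Fox and B. Sudakov, \emph{Dependent random choice}, Random Structures Algorithms
\textbf{38} (2011), 68--99.

\bibitem{GRR00} R. L. Graham, V. R\"odl and A. Ruci\'nski, \emph{On graphs with linear Ramsey
numbers}, J. Graph Theory \textbf{35} (2000), 176--192.

\bibitem{JP16} K. Johst and Y. Person, \emph{On the multicolor Ramsey number of a graph with $m$
edges}, Discrete Math. \textbf{339} (2016), 2857--2860.

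\bibitem{KS26} A. Khamseh and M. H. Safareh, \emph{The $(t-1)$-chromatic Ramsey number of cycles for
three colours}, arXiv:2611.11187.

\bibitem{Lee17} C. Lee, \emph{Ramsey numbers of degenerate graphs}, Ann. of Math. (2) \textbf{185}
(2017), 791--829.

\bibitem{McD72} C. J. H. McDiarmid, \emph{The solution of a timetabling problem}, J. Inst. Math. Appl.
\textbf{9} (1972), 23--34.

\bibitem{Ram30} F. P. Ramsey, \emph{On a problem of formal logic}, Proc. London Math. Soc. (2)
\textbf{30} (1930), 264--286.

\bibitem{SS78} N. Sauer and J. Spencer, \emph{Edge disjoint placement of graphs}, J. Combin. Theory
Ser. B \textbf{25} (1978), 295--302.

\bibitem{Sud11} B. Sudakov, \emph{A conjecture of Erd\H{o}s on graph Ramsey numbers}, Adv. Math.
\textbf{227} (2011), 601--609.

\bibitem{YM26} G. Yang and Y. Mao, \emph{The logarithm of the multicolour Ramsey number $R_r(k)$ has
order of magnitude $rk\log r$}, arXiv:2612.46683.

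\end{thebibliography}

\end{document}
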